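# Weak Inverse Mean Curvature Flow as a Convex Problem: Error Estimates Through Jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the weak inverse mean curvature flow of Huisken and Ilmanen, jumps included, is the solution of a single convex minimization problem. The minimal value is zero, and the value at any competitor bounds its distance to the flow with explicit constants. Restricting the problem to finite elements of degree $k$ gives a scheme that has no regularization parameter. We prove that the computed arrival time converges with order $h^{(k+1)/(k+3)}$ in $L^2$ along the flow. This holds in every dimension, on unfitted shape-regular meshes, and with no regularity beyond that of a weak solution. We also obtain rates for the elliptic and $p$-harmonic regularizations of the flow.

## 1. Introduction

The subject of this paper is the computation of the solution to the (formal) exterior problem

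$$
\operatorname{div}_g\left(\frac{\nabla_g u}{|\nabla u|_g}\right)=|\nabla u|_g\ \text{ in }\mathbb R^d\setminus\bar E,\qquad u=0\ \text{ on }\partial E,\qquad u(x)\to\infty\ \text{ as }|x|\to\infty. \tag{1.1}
$$

Here $d\ge2$, $g$ is a smooth Riemannian metric on $\mathbb R^d$, and $E$ is a nonempty bounded open set with smooth boundary, not necessarily connected. Where $u$ is smooth and $\nabla u\neq0$, the surfaces $\{u=t\}$ move outward with speed equal to the reciprocal of their mean curvature. In general they develop singularities and jump across regions of positive volume, on which $u$ is constant.

Huisken and Ilmanen [12] introduced a notion of weak solution that accounts for the jumps, and used it to prove the Riemannian Penrose inequality. It has since become a standard tool in general relativity and in the study of scalar curvature; see, e.g., [4, 21]. Their definition requires $u$ to minimize a functional that itself depends on $u$. It is thus a fixed point condition, and solutions are usually constructed by approximation. One either replaces $|\nabla u|_g$ by

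$$
\sqrt{\varepsilon^2+|\nabla u|_g^2},\qquad\varepsilon>0, \tag{1.2}
$$

as in [12], or lets $p\to1$ in a $p$-Laplace equation [13, 18]. The latter limit has been studied further in [3, 7], but we know of no rate for it.

The numerical analysis of (1.1) has relied on (1.2). Feng, Neilan and Prohl [10] proved finite element error estimates for fixed $\varepsilon$, and convergence without a rate as $\varepsilon$ and the mesh size $h$ tend to zero. Kröner [16] bounded the constants in such estimates by exponentials of inverse powers of $\varepsilon$; see also [15]. A rate for the regularization error, and hence for the total error, is recorded as an open problem in [14].

We obtain rates through a new characterization of the flow. Up to a final time $T$, the function $e^{-2u}$ is the only $\beta$ that solves

$$
\text{minimize}\quad \tfrac12\operatorname{TV}(\beta)-(1-e^{-T})\operatorname{Flux}(\mathbf q)\qquad\text{subject to}\quad \operatorname{div}\mathbf q=0,\quad|\mathbf q|^2\le\min\{\beta,1\}, \tag{1.3}
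$$

with $\beta=1$ on $E$ and $\beta=e^{-2T}$ far away. This problem is convex, and its objective is an *a posteriori* error bound. Solving it with finite elements of degree $k$ gives an arrival time $U_h$ such that

$$
\left(\int_0^T\!\!\int_{\{u=t\}}|U_h-t|^2\right)^{1/2}\le ch^{\mu},\qquad\|U_h-\min\{u,T\}\|_{L^{3d/(d-1)}}\le ch^{2\mu/3},\qquad\mu=\frac{k+1}{k+3}.
$$

For $k=1$ the orders are $1/2$ and $1/3$, and they are attained by solving one second-order cone program. To our knowledge these are the first convergence rates for any numerical approximation of the weak flow. We do not claim that the exponents are optimal.

Several ingredients have precedents. Calibrations of the weak flow appear in [12, §3] and [17, 21]. Problem (1.3) is related to the continuous max-flow min-cut theorem [19]. A constraint of the form $|\mathbf q|^2\le\beta$ occurs in the programs of Headrick and Zwiebach [11] for minimal-area metrics. Describing an evolution by a convex functional with minimum zero goes back to Brezis and Ekeland [5]. Our discrete competitor is built by making room at the boundary, mollifying and interpolating, as Bartels, Nochetto and Salgado [2] do for the total variation flow; see also [20].

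Section 2 fixes notation and proves two approximation results. The convex principle and the error bounds that come with it are in Section 3. Section 4 defines the scheme and proves the rates, and Section 5 reduces the case $k=1$ to a cone program that may be solved inexactly. In Section 6 we estimate the error of the two classical regularizations.

## 2. Notation and Preliminaries

Gradients, divergences, distances and integrals are Euclidean unless marked otherwise. The metric enters through

$$
\gamma=\sqrt{\det g},\qquad A=\gamma^2g^{-1},\qquad B=A^{-1},\qquad|\xi|_A=(A\xi\cdot\xi)^{1/2},\qquad|\mathbf q|_B=(B\mathbf q\cdot\mathbf q)^{1/2}.
$$

Then $\mathbf q\cdot\xi\le|\mathbf q|_B|\xi|_A$ and $|\nabla w|_A=\gamma|\nabla w|_g$. If $\mathbf q=\gamma X$, then $|\mathbf q|_B=|X|_g$ and $\operatorname{div}\mathbf q=\gamma\operatorname{div}_gX$. We write $\mathcal H$ for the $(d-1)$-dimensional Hausdorff measure of $g$.

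Let $D\supset\bar E$ be a bounded polyhedral Lipschitz domain and set $\Omega=D\setminus\bar E$. If $\phi$ is Lipschitz and vanishes on $\partial\Omega$, then $\phi\in W^{1,1}_0(\Omega)$. Hence

$$
\int_\Omega\mathbf q\cdot\nabla\phi=0\qquad\text{for all }\mathbf q\in L^\infty(\Omega)^d\text{ with }\operatorname{div}\mathbf q=0\text{ in }\Omega, \tag{2.1}
$$

and we have the Sobolev inequality

$$
\|\phi\|_{L^{d/(d-1)}(\Omega)}\le C_S\int_\Omega|\nabla\phi|_A. \tag{2.2}
$$

Let $\mathcal T_h$ be a conforming shape-regular triangulation of $D$ into closed simplices $S$ of diameter $h_S\le h$. It need not be quasi-uniform or fitted to $\partial E$. Fix $k\ge1$. We denote by $\mathcal I_h$ the Lagrange interpolant of degree $k$, and by $\Pi_h$ the Raviart–Thomas interpolant onto $\mathbb P_k^d+x\,\mathbb P_k$. For smooth $w$ and $\mathbf q$,

$$
\begin{aligned}
\|w-\mathcal I_hw\|_{L^\infty(S)}+h_S\|\nabla(w-\mathcal I_hw)\|_{L^\infty(S)}&\le ch_S^{k+1}\|D^{k+1}w\|_{L^\infty(S)},\\
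\|\mathbf q-\Pi_h\mathbf q\|_{L^\infty(S)}&\le ch_S^{k+1}\|D^{k+1}\mathbf q\|_{L^\infty(S)}.
\end{aligned}\tag{2.3}
$$

The normal component of $\Pi_h\mathbf q$ is continuous across faces. If $\operatorname{div}\mathbf q=0$ on $S$, then $\Pi_h\mathbf q|_S$ is divergence free and belongs to $\mathbb P_k^d$. See [9] for these facts.

The letter $c$ stands for constants that may depend on the data, on $k$ and on shape regularity, but not on the parameters $h$, $\eta$ and $\varepsilon$.

### 2.1. Mollification and Interpolation

Fix a kernel $\rho=\zeta^{k(k+1)}$ of integral one, where $\zeta\ge0$ is smooth, even and supported in the unit ball. For $0<\eta\le1$ let $\rho_\eta=\eta^{-d}\rho(\cdot/\eta)$ and $w_\eta=w*\rho_\eta$.

Set $\alpha=k/(k+1)\ge1/2$. For $1\le j\le k$ we have $|D^j\rho|\le c\zeta^{k(k+1)-j}\le c\rho^\alpha$. If $f\ge0$ is bounded, Jensen's inequality therefore gives

$$
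(f*|D^j\rho_\eta|)(x)\le c\eta^{-j}\int_{|y|\le1}\big(f(x-\eta y)\rho(y)\big)^\alpha dy\le c\eta^{-j}f_\eta(x)^\alpha, \tag{2.4}
$$

where $c$ depends on $\|f\|_{L^\infty}$.

**Proposition 2.1** (Total variation of the interpolant). *Let $h\le\eta\le1$. Let $w$ be Lipschitz on $\mathbb R^d$, with $\nabla w$ supported in $\{x\in D:\operatorname{dist}(x,\partial D)\ge2\eta\}$. Then*

$$
\int_D|\nabla\mathcal I_hw_\eta|_A\le\int_D|\nabla w|_A+c\left(\eta^2+(h/\eta)^{k+1}\right),
$$

*where $c$ depends on $w$ only through its Lipschitz constant.*

*Proof.* Define

$$
m(x)=\int|\nabla w(y)|_{A(x)}\,\rho_\eta(x-y)\,dy,\qquad\theta=(h/\eta)^{k+1},\qquad M=m+\theta.
$$

Then $|\nabla w_\eta|_A\le m\le M\le c$. For fixed $\xi$, the first and second derivatives of $x\mapsto|\xi|_{A(x)}$ are bounded by $c|\xi|$. Since $\rho$ is even, Fubini's theorem and a Taylor expansion give

$$
\int_Dm\le\int_D|\nabla w|_A+c\eta^2. \tag{2.5}
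$$

The function $m$ is comparable to $|\nabla w|*\rho_\eta$. Thus (2.4) yields

$$
|\nabla M|\le c\eta^{-1}M^\alpha,\qquad|D^{j+1}w_\eta|\le c\eta^{-j}M^\alpha\le c\eta^{-j}M^{1/2},\quad1\le j\le k. \tag{2.6}
$$

By the first inequality, $M^{1/(k+1)}$ has gradient at most $c/\eta$. It is also bounded below by $h/\eta$. Consequently $\max_SM\le c\min_SM$ on every simplex.

Let $r=\mathcal I_hw_\eta-w_\eta$. From (2.3), (2.6) and $|\nabla w_\eta|\le cM$ we obtain the pointwise bounds

$$
|r|\le c\frac{h^{k+1}}{\eta^k}M^{1/2},\qquad|\nabla r|\le c\frac{h^k}{\eta^k}M^{1/2},\qquad\left|\operatorname{div}\frac{A\nabla w_\eta}{M}\right|\le\frac c\eta M^{-1/2}.
$$

Young's inequality gives

$$
|\nabla w_\eta+\nabla r|_A\le\frac M2+\frac{|\nabla w_\eta+\nabla r|_A^2}{2M}\le M+\frac{A\nabla w_\eta}{M}\cdot\nabla r+\frac{|\nabla r|_A^2}{2M}.
$$

We integrate over $D$. Since $\nabla w_\eta$ vanishes near $\partial D$, the middle term can be integrated by parts, and it contributes at most $c\theta$. The last term contributes at most $c(h/\eta)^{2k}\le c\theta$. Together with (2.5), this proves the claim. ∎

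**Remark 2.2** (Comparison with earlier bounds). The corresponding excess in [2], for $BV$ functions and $k=1$, is $\eta+h/\eta$. Proposition 2.1 squares both terms for Lipschitz functions. A related gain for finite differences was obtained in [6].

Mollification also preserves the quadratic constraint of (1.3) up to second order, although the metric varies.

**Lemma 2.3** (Mollified constraint). *Let $x\in\bar D$, and assume that $|\mathbf q|_B^2\le\beta\le1$ a.e. within distance $\eta$ of $x$. Then $|\mathbf q_\eta(x)|_{B(x)}^2\le\beta_\eta(x)+c\eta^2$.*

*Proof.* Let $\langle\cdot\rangle$ denote the average against $\rho_\eta(y)\,dy$. Write $\mathbf q(x-y)=\bar{\mathbf q}+\mathbf r(y)$ with $\bar{\mathbf q}=\mathbf q_\eta(x)$, and let $B^y=B(x-y)$. Since $\langle\mathbf r\rangle=0$,

$$
\beta_\eta(x)\ge\langle B^y\rangle\bar{\mathbf q}\cdot\bar{\mathbf q}+2\big\langle(B^y-B^0)\bar{\mathbf q}\cdot\mathbf r\big\rangle+\langle B^y\mathbf r\cdot\mathbf r\rangle.
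$$

Because $\rho$ is even, the first term is at least $|\bar{\mathbf q}|^2_{B(x)}-c\eta^2$. The other two are together at least $\langle c^{-1}|\mathbf r|^2-c\eta|\mathbf r|\rangle\ge-c\eta^2$. ∎

## 3. The Inverse Mean Curvature Flow

### 3.1. Weak Solutions and their Calibrations

Following [12], a *weak solution* of (1.1) is a locally Lipschitz function $u:\mathbb R^d\to[0,\infty)$ that vanishes on $\bar E$, tends to infinity at infinity, and satisfies

$$
\int_K\big(|\nabla u|_A+u|\nabla u|_A\big)\le\int_K\big(|\nabla w|_A+w|\nabla u|_A\big) \tag{3.1}
$$

for every compact $K\subset\mathbb R^d\setminus\bar E$ and every locally Lipschitz $w$ equal to $u$ outside $K$. In [12] the solution is negative inside $E$, and we have taken its positive part. We assume throughout that a weak solution exists. By [12, Theorem 3.1] this is so, in particular, whenever $g$ is asymptotically flat.

Fix $T>0$ and choose $D$ so that it contains the compact set $\{u\le T\}$. This can be arranged with a barrier. For example, if $g$ is Euclidean and $E\subset\{|x|<R\}$, comparison with expanding spheres [12, Theorem 2.2] shows that any $D\supset\{|x|\le Re^{T/(d-1)}\}$ will do. We set

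$$
\ell=e^{-T},\qquad u_T=\min\{u,T\},\qquad v=e^{-u_T},\qquad\mathcal O_r=\{x:\operatorname{dist}(x,\mathbb R^d\setminus E)<r\}.
$$

The function $v$ is Lipschitz on $\mathbb R^d$ and takes values in $[\ell,1]$.

The existence of a calibration outside $E$ is known; see [21, Lemma 2.3.4]. We include the short argument and then continue the field a little way into $E$.

**Lemma 3.1** (Calibration). *There are $r_0,c_0>0$ and a locally bounded field $\boldsymbol\sigma$ on $\mathbb R^d$, divergence free in $\mathcal O_{r_0}$, such that*

$$
|\boldsymbol\sigma|_B\le v,\qquad\boldsymbol\sigma\cdot\nabla v=v|\nabla v|_A\qquad\text{a.e. in }\mathbb R^d\setminus\bar E, \tag{3.2}
$$

*and $|\boldsymbol\sigma|_B\le1+c_0\operatorname{dist}(\cdot,\partial E)$ a.e. in $E$.*

*Proof.* Let $\phi\in C_c^\infty(\mathbb R^d\setminus\bar E)$. Taking $w=u+s\phi$ in (3.1) and letting $s\downarrow0$ gives $-\int\phi|\nabla u|_A\le\pi(\nabla\phi)$, where

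$$
\pi(\xi)=\int_{\{\nabla u\ne0\}}\frac{A\nabla u}{|\nabla u|_A}\cdot\xi+\int_{\{\nabla u=0\}}|\xi|_A.
$$

On fields over $\mathbb R^d\setminus\bar E$, the functional $\pi$ is sublinear and bounded by the norm $\int|\xi|_A$. By the Hahn–Banach theorem, the map $\nabla\phi\mapsto-\int\phi|\nabla u|_A$ extends to a linear functional $\xi\mapsto\int\mathbf z\cdot\xi$ that is dominated by $\pi$. It follows that

$$
|\mathbf z|_B\le1,\qquad\mathbf z\cdot\nabla u=|\nabla u|_A,\qquad\operatorname{div}\mathbf z=|\nabla u|_A.
$$

Hence $\boldsymbol\sigma=-e^{-u}\mathbf z$ is divergence free in $\mathbb R^d\setminus\bar E$ and satisfies (3.2).

Now let $\phi\in C_c^\infty(\mathbb R^d)$. The integral of $\boldsymbol\sigma\cdot\nabla\phi$ over $\mathbb R^d\setminus\bar E$ does not change if $\phi$ is multiplied by $(1-\operatorname{dist}_g(\cdot,E)/s)_+$. Letting $s\downarrow0$, we see that its modulus is at most $\int_{\partial E}|\phi|\,d\mathcal H$. So there is a function $\vartheta$ on $\partial E$ with $|\vartheta|\le1$ and

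$$
\int_{\mathbb R^d\setminus\bar E}\boldsymbol\sigma\cdot\nabla\phi=\int_{\partial E}\vartheta\phi\,d\mathcal H. \tag{3.3}
$$

On an inner collar $N$ of $\partial E$ we use geodesic normal coordinates $(y,s)\in\partial E\times(0,s_0)$. There $\gamma\,dx=J(y,s)\,d\mathcal H(y)\,ds$, where $J$ is smooth and bounded away from zero, and $J(y,0)=1$. Put $\boldsymbol\sigma=\gamma\,\vartheta(y)J^{-1}\partial_s$ in $N$, and $\boldsymbol\sigma=0$ in $E\setminus N$. Then $|\boldsymbol\sigma|_B\le J^{-1}\le1+cs$ in $N$. If $\phi$ vanishes near $E\setminus N$, then

$$
\int_N\boldsymbol\sigma\cdot\nabla\phi=\int_{\partial E}\int_0^{s_0}\vartheta\,\partial_s\phi\,ds\,d\mathcal H=-\int_{\partial E}\vartheta\phi\,d\mathcal H.
$$

This cancels (3.3), so $\boldsymbol\sigma$ is divergence free in $\mathcal O_{r_0}$ for small $r_0$. ∎

Let $\mathcal X$ be the set of Lipschitz functions on $\bar D$ that equal $1$ on $\bar E$ and $\ell$ on $\partial D$. For a bounded field $\mathbf q$ that is divergence free in $\Omega$, define

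$$
\Phi(\mathbf q)=\int_\Omega\mathbf q\cdot\nabla\chi,\qquad\chi\in\mathcal X.
$$

By (2.1), this number does not depend on $\chi$. It is $1-\ell$ times the flux of $\mathbf q$ into $E$.

Let $P=\Phi(\boldsymbol\sigma)/(1-\ell)$. The choice $\chi=v$ shows that $P>0$, and (3.3) shows that $P\le\mathcal H(\partial E)$. Given an interval $I\subset[\ell,1]$ of positive length, the choice $\chi=\ell+(1-\ell)|I\cap[\ell,v]|/|I|$ gives $\int_{\{v\in I\}}v|\nabla v|_A=P|I|$. This is the exponential growth of area along the flow. We only need its consequence

$$
\int_{\{v\in I\}}|\nabla v|_A\le\frac P\ell|I|. \tag{3.4}
$$

### 3.2. A Convex Variational Principle

Let $\mathcal K$ be the set of pairs $(\beta,\mathbf q)$, with $\beta$ Lipschitz on $\bar D$ and $\mathbf q\in L^\infty(\Omega)^d$, such that

$$
\beta=1\ \text{on }\bar E,\qquad\beta=\ell^2\ \text{on }\partial D,\qquad\operatorname{div}\mathbf q=0\ \text{in }\Omega,\qquad|\mathbf q|_B^2\le\min\{\beta,1\}\ \text{a.e. in }\Omega.
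$$

We define the *gap* of such a pair by

$$
\mathcal G(\beta,\mathbf q)=\frac12\int_\Omega|\nabla\beta|_A-\Phi(\mathbf q). \tag{3.5}
$$

Both $\mathcal K$ and $\mathcal G$ are convex, and neither involves $u$. To a pair in $\mathcal K$ we associate

$$
b=\big(\min\{1,\max\{\beta,\ell^2\}\}\big)^{1/2},\qquad U=-\log b, \tag{3.6}
$$

and we call $U$ its *arrival time*.

Note that $b\in\mathcal X$, $|\mathbf q|_B\le b$ and $b|\nabla b|_A\le\frac12|\nabla\beta|_A$. Evaluating $\Phi$ with $\chi=b$, we find

$$
\mathcal G(\beta,\mathbf q)\ge\int_\Omega\mathcal R,\qquad\mathcal R:=b|\nabla b|_A-\mathbf q\cdot\nabla b\ge0. \tag{3.7}
$$

The following identity relates $\mathcal R$ to the exact flow. The test function in its proof is of Picone type; cf. [1].

**Lemma 3.2** (Gap identity). *For every pair in $\mathcal K$ we have $\int_\Omega\mathcal R=I_1+I_2+I_3$, where*

$$
I_1=\int_\Omega b\left(|\nabla b|_A-\frac{\boldsymbol\sigma}{v}\cdot\nabla b\right),\qquad I_2=\int_\Omega\frac{(b-v)^2}{2v}|\nabla v|_A,\qquad I_3=\int_\Omega\big(b|\nabla v|_A-\mathbf q\cdot\nabla v\big).
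$$

*All three integrands are nonnegative.*

*Proof.* Since $b,v\in\mathcal X$, we have $\int_\Omega\mathbf q\cdot\nabla b=\int_\Omega\mathbf q\cdot\nabla v$. Next apply (2.1) to $\boldsymbol\sigma$ and $\phi=(b^2-v^2)/(2v)$. By (3.2) this gives

$$
\int_\Omega\frac bv\,\boldsymbol\sigma\cdot\nabla b=\int_\Omega\frac{b^2+v^2}{2v}|\nabla v|_A=I_2+\int_\Omega b|\nabla v|_A.
$$

The identity follows from these two equalities. The signs follow from $|\boldsymbol\sigma|_B\le v$ and $|\mathbf q|_B\le b$. ∎

**Theorem 3.3** (The gap bounds the error). *Let $(\beta,\mathbf q)\in\mathcal K$ have gap $\mathcal G$ and arrival time $U$. Then*

$$
\int_0^T\!\!\int_{\{u=t\}}|U-t|^2\,d\mathcal H\,dt\le2e^{2T}\mathcal G, \tag{3.8}
$$

$$
\|U-u_T\|^3_{L^{3d/(d-1)}(D)}\le12\,C_S\,e^{5T}\mathcal G, \tag{3.9}
$$

$$
\sup_{0<t\le T}\int_{\{U<t\}\triangle\{u<t\}}|\nabla u_T|_A\le4e^{3T/2}\big(\mathcal H(\partial E)\,\mathcal G\big)^{1/2}. \tag{3.10}
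$$

*Proof.* Let $\delta=b-v$. Then $|\delta|\le1$, $|U-u_T|\le|\delta|/\ell$ and $|\nabla u_T|_A=|\nabla v|_A/v$. We prove the three bounds in turn.

(3.8): By the coarea formula, the left hand side equals $\int_\Omega|U-u_T|^2|\nabla u_T|_A$. This is at most $2\ell^{-2}I_2$, and $I_2\le\mathcal G$ by (3.7) and Lemma 3.2.

(3.9): Apply (2.1) to $\boldsymbol\sigma$ and $\delta^3$. This gives $\int_\Omega\delta^2\boldsymbol\sigma\cdot\nabla b=\int_\Omega\delta^2v|\nabla v|_A$, and therefore

$$
\int_\Omega\delta^2v|\nabla b|_A=\int_\Omega\delta^2v|\nabla v|_A+\int_\Omega\delta^2v\left(|\nabla b|_A-\frac{\boldsymbol\sigma}v\cdot\nabla b\right)\le2I_2+\ell^{-1}I_1.
$$

It follows that

$$
\int_\Omega|\nabla(\delta^3)|_A\le3\int_\Omega\delta^2\big(|\nabla b|_A+|\nabla v|_A\big)\le3\big(\ell^{-2}I_1+2\ell^{-1}I_2+2I_2\big)\le12\ell^{-2}\mathcal G.
$$

We conclude by applying (2.2) to $\delta^3$.

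(3.10): For $s\in[\ell,1]$ let $b_s=\max\{b,s\}$ and $v_s=\max\{v,s\}$. These functions agree on $\partial\Omega$. Since $\mathcal R\ge0$, (2.1) gives

$$
\mathcal G\ge\int_{\Omega\cap\{b>s\}}\mathcal R=\int_\Omega\big(b_s|\nabla b_s|_A-\mathbf q\cdot\nabla v_s\big)\ge\int_\Omega\frac{b_s}v\boldsymbol\sigma\cdot\nabla b_s-\int_{\{v>s\}}b|\nabla v|_A.
$$

Applying (2.1) to $\boldsymbol\sigma$ and $(b_s^2-v_s^2)/(2v)$, we rewrite this as

$$
\mathcal G\ge\int_\Omega\left[\frac{b_s^2-v_s^2}{2v}+(v-b)\mathbf 1_{\{v>s\}}\right]|\nabla v|_A.
$$

There are four cases for the bracket:

- If $b,v\le s$, it vanishes.
- If $b,v>s$, it equals $(b-v)^2/(2v)\ge0$.
- If $v\le s<b$, it equals $(b^2-s^2)/(2v)\ge b-s$.
- If $b\le s<v$, it equals $s-b+(v-s)^2/(2v)\ge s-b$.

With $Z_s=\{b>s\}\triangle\{v>s\}$, we have shown that

$$
\int_{Z_s}|b-s|\,|\nabla v|_A\le\mathcal G\qquad\text{for all }s\in[\ell,1]. \tag{3.11}
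$$

Now let $\theta>0$. The set $Z_s$ is covered by

$$
\{b>s,\ v\le s-\theta\},\qquad\{b\le s,\ v>s+\theta\},\qquad\{|v-s|\le\theta\}.
$$

If the first set is nonempty, then $s-\theta\in[\ell,1]$, the set lies in $Z_{s-\theta}$, and $|b-(s-\theta)|\ge\theta$ on it. The same holds for the second set with $s+\theta$. Thus (3.11) and (3.4) give

$$
\int_{Z_s}|\nabla v|_A\le\frac{2\mathcal G}\theta+\frac{2P\theta}\ell.
$$

The infimum over $\theta$ is $4(P\mathcal G/\ell)^{1/2}$. It remains to take $s=e^{-t}$ and to use $|\nabla u_T|_A\le|\nabla v|_A/\ell$. ∎

**Theorem 3.4** (Convex variational principle). *The minimum of $\mathcal G$ over $\mathcal K$ is zero, and it is attained at $(e^{-2u_T},\boldsymbol\sigma)$. Every minimizer $(\beta,\mathbf q)$ satisfies $\beta=e^{-2u_T}$.*

*Proof.* By (3.7), $\mathcal G\ge0$. By (3.2), the pair $(v^2,\boldsymbol\sigma)$ lies in $\mathcal K$ and has zero gap. Suppose that $\mathcal G(\beta,\mathbf q)=0$. Then $b=v$ by (3.9). Since $b^2$ is a truncation of $\beta$, we have $|\nabla\beta|_A=|\nabla(b^2)|_A+|\nabla(\beta-b^2)|_A$ a.e. Equality in (3.7) forces $\nabla(\beta-b^2)=0$, and the boundary conditions give $\beta=b^2$. ∎

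**Remark 3.5** (The three error measures). Estimate (3.8) measures the error in arrival time on the evolving surfaces, and (3.9) also covers the jump regions. Estimate (3.10) compares the enclosed regions at every single time. Its weight vanishes on the jump regions. Without the weight, an arbitrarily small delay of a jump would produce an error of order one.

**Remark 3.6** (General manifolds). Coordinates play no role in this section. Theorems 3.3 and 3.4 hold, with the same proofs, for a proper weak solution on any connected noncompact Riemannian manifold.

## 4. Discretization

We now minimize $\mathcal G$ over a finite dimensional subset of $\mathcal K$. By Theorem 3.3, the error analysis reduces to finding one discrete pair with a small gap.

### 4.1. The Finite Element Scheme

Let $\mathcal T_h^\Omega$ be the set of simplices that meet $\Omega$. We use the following sets.

- $\mathbb V_h$ consists of the continuous piecewise $\mathbb P_k$ functions that equal $\ell^2$ on $\partial D$ and equal $1$ on every simplex meeting $\bar E$.
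- $\mathbf X_h$ consists of the fields that are divergence free and in $\mathbb P_k^d$ on each $S\in\mathcal T_h^\Omega$, with continuous normal component across the faces shared by two such simplices.

Define

$$
\mathcal K_h=\left\{(\beta_h,\mathbf q_h)\in\mathbb V_h\times\mathbf X_h:\ |\mathbf q_h|_B^2\le\min\{\beta_h,1\}\ \text{ on every }S\in\mathcal T_h^\Omega\right\}.
$$

Elements of $\mathbf X_h$ are divergence free in $\Omega$, so $\mathcal K_h\subset\mathcal K$. The scheme is to find

$$
(\beta_h,\mathbf q_h)\in\operatorname*{arg\,min}_{\mathcal K_h}\mathcal G \tag{4.1}
$$

and to let $U_h$ be the arrival time (3.6) of this pair.

The set $\mathcal K_h$ is closed and convex. On it $\mathbf q_h$ is bounded and $\mathcal G$ is coercive in $\beta_h$. Hence a minimizer exists whenever $\mathcal K_h$ is nonempty, which we show below for small $h$. Our estimates hold for every minimizer.

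### 4.2. A Priori Error Analysis

Mollifying $(v^2,\boldsymbol\sigma)$ directly would violate the constraints near $\partial E$, so we first make room there. In [2] this is done by dilating the domain, at a cost that is linear in $\eta$. We rescale the values of $v$ instead, and the cost is quadratic.

**Lemma 4.1** (A competitor with a margin). *For every sufficiently small $\eta>0$ there are $\hat\beta$ and $\hat{\mathbf q}$ on $\mathbb R^d$ with the following properties.*

1. *We have $\ell^2\le\hat\beta\le1$ and $|\nabla\hat\beta|\le c$. Moreover, $\hat\beta=1$ within distance $2\eta$ of $E$, and $\hat\beta=\ell^2$ on $\{u\ge T\}$.*
2. *In $\mathcal O_{3\eta}$ we have $\operatorname{div}\hat{\mathbf q}=0$ and $|\hat{\mathbf q}|_B^2\le\hat\beta$.*
3. *The gap satisfies $\mathcal G(\hat\beta,\hat{\mathbf q})\le c\eta^2$.*

*Proof.* Let $a=\eta\max\{2\operatorname{Lip}(v),3c_0\}$, and assume that $3\eta\le r_0$ and $3a<1-\ell$. For $s\in[\ell,1]$ define

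$$
\Theta(s)=\min\big\{1,\ \max\{\ell,\ (1-a)s,\ 2s-1+2a\}\big\}.
$$

Then $0\le\Theta'\le2$ and $\Theta(s)\ge(1-a)s$. Moreover,

$$
\Theta(s)=1\ \text{ for }s\ge1-a,\qquad\Theta(s)=\max\{\ell,(1-a)s\}\ \text{ for }s\le1-3a.
$$

We set $\hat\beta=\Theta(v)^2$ and $\hat{\mathbf q}=(1-a)\boldsymbol\sigma$.

Property 1 holds because $v\ge1-a$ within distance $2\eta$ of $E$. For property 2 we use Lemma 3.1. Outside $E$ it gives $|\hat{\mathbf q}|_B\le(1-a)v\le\Theta(v)$. In $E\cap\mathcal O_{3\eta}$ it gives $|\hat{\mathbf q}|_B\le(1-a)(1+3c_0\eta)\le1=\hat\beta$.

To prove property 3, evaluate $\Phi$ with $\chi=\Theta(v)$. By (3.2),

$$
\mathcal G(\hat\beta,\hat{\mathbf q})=\int_\Omega\Theta'(v)\big(\Theta(v)-(1-a)v\big)|\nabla v|_A.
$$

The integrand vanishes a.e. on $\{v\le1-3a\}$. Elsewhere, $\Theta(v)-(1-a)v\le4a$. Hence (3.4) gives $\mathcal G(\hat\beta,\hat{\mathbf q})\le24Pa^2/\ell$. ∎

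**Theorem 4.2** (Convergence rates). *Let $\mu=(k+1)/(k+3)$. There are $h_0,c>0$ such that, for $h\le h_0$, problem (4.1) has a solution, and every solution satisfies $\mathcal G(\beta_h,\mathbf q_h)\le ch^{2\mu}$. Consequently,*

$$
\left(\int_0^T\!\!\int_{\{u=t\}}|U_h-t|^2\,d\mathcal H\,dt\right)^{1/2}+\sup_{0<t\le T}\int_{\{U_h<t\}\triangle\{u<t\}}|\nabla u_T|_A\le ch^\mu,
$$

$$
\|U_h-u_T\|_{L^{3d/(d-1)}(D)}\le ch^{2\mu/3}.
$$

*Proof.* Let $\eta=h^\mu$, so that $h\le\eta$ and $(h/\eta)^{k+1}=\eta^2$. We take $h_0$ so small that Lemma 4.1 applies and $2\eta\le\operatorname{dist}(\{u\le T\},\partial D)$. With the pair from that lemma, we consider

$$
\tilde\beta=\mathcal I_h\hat\beta_\eta,\qquad\tilde{\mathbf q}=\kappa\,\Pi_h\hat{\mathbf q}_\eta,
$$

where $\kappa\in(0,1]$ will be chosen. We check that this pair lies in $\mathcal K_h$ and then estimate its gap.

*Linear constraints.* A simplex that meets $\bar E$ lies within distance $\eta$ of $E$, so $\hat\beta_\eta=1$ on it. Also $\hat\beta_\eta=\ell^2$ on $\partial D$. Hence $\tilde\beta\in\mathbb V_h$. Every $S\in\mathcal T_h^\Omega$ lies in $\mathcal O_{2\eta}$, where $\hat{\mathbf q}_\eta$ is divergence free. Hence $\tilde{\mathbf q}\in\mathbf X_h$.

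*Quadratic constraint.* The derivatives of order $k+1$ of $\hat\beta_\eta$ and $\hat{\mathbf q}_\eta$ are bounded on $\bar D$ by $c\eta^{-k-1}$. By (2.3), on each $S\in\mathcal T_h^\Omega$,

$$
|\tilde\beta-\hat\beta_\eta|+|\Pi_h\hat{\mathbf q}_\eta-\hat{\mathbf q}_\eta|\le c\eta^2. \tag{4.2}
$$

In particular $\tilde\beta\ge\ell^2/2$ there, if $h_0$ is small. Lemma 2.3, (4.2) and $\hat\beta_\eta\le1$ now give

$$
|\Pi_h\hat{\mathbf q}_\eta|_B^2\le\hat\beta_\eta+c\eta^2\le\min\{\tilde\beta,1\}+c\eta^2\le(1+c_1\eta^2)\min\{\tilde\beta,1\}
$$

for some constant $c_1$. With $\kappa=(1+c_1\eta^2)^{-1/2}$ we obtain $(\tilde\beta,\tilde{\mathbf q})\in\mathcal K_h$.

*Total variation.* Both $\hat\beta$ and $\tilde\beta$ are constant on $E$, so Proposition 2.1 gives

$$
\int_\Omega|\nabla\tilde\beta|_A\le\int_\Omega|\nabla\hat\beta|_A+c\eta^2.
$$

*Flux.* Fix a smooth function $\chi$ on $\mathbb R^d$ that equals $1$ near $\bar E$ and $\ell$ near $\mathbb R^d\setminus D$. For small $\eta$, the function $\chi_\eta$ has the same properties. Since $\rho$ is even,

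$$
\Phi(\hat{\mathbf q}_\eta)=\int\hat{\mathbf q}_\eta\cdot\nabla\chi=\int\hat{\mathbf q}\cdot\nabla\chi_\eta=\Phi(\hat{\mathbf q}).
$$

By (4.2) and the choice of $\kappa$, we also have $|\Phi(\tilde{\mathbf q})-\Phi(\hat{\mathbf q}_\eta)|\le c\eta^2$.

Altogether,

$$
\mathcal G(\beta_h,\mathbf q_h)\le\mathcal G(\tilde\beta,\tilde{\mathbf q})\le\mathcal G(\hat\beta,\hat{\mathbf q})+c\eta^2\le ch^{2\mu}.
$$

The error estimates follow from Theorem 3.3. ∎

**Corollary 4.3** (Maximum norm). *Extend $U_h$ by $T$ outside $D$, and let $s=h^{2\mu/(d+2)}$. Then*

$$
\|U_h*\rho_s-u_T\|_{L^\infty(\mathbb R^d)}\le ch^{2\mu/(d+2)}.
$$

*Proof.* Since $u_T$ is Lipschitz, $|u_T*\rho_s-u_T|\le cs$. Hölder's inequality and Theorem 4.2 give $|(U_h-u_T)*\rho_s|\le cs^{-(d-1)/3}h^{2\mu/3}=cs$. ∎

**Remark 4.4** (Sharpness of the gap bound). The power of $\mathcal G$ in (3.8) cannot be improved. The pair of Lemma 4.1 has gap $O(a^2)$. Its arrival time exceeds $t$ by at least $a$ on $\{u=t\}$, for all $t\in(0,T)$ outside two intervals of length $O(a)$.

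## 5. Solution of the Discrete Problem

Problem (4.1) has finitely many unknowns, but it imposes a constraint at every point and involves integrals of the metric. For $k=1$ both can be removed without loss of order.

On each simplex choose constant symmetric matrices $A_S$ and $B_S$ such that

$$
A\le A_S\le(1+c_2h)A,\qquad B\le B_S\le(1+c_2h)B\qquad\text{on }S, \tag{5.1}
$$

with $c_2$ independent of $h$. Suitable multiples of the values at the barycenter have this property. We minimize

$$
\mathcal G_h(\beta_h,\mathbf q_h)=\frac12\sum_{S\in\mathcal T_h}|S|\,\big|\nabla\beta_h|_S\big|_{A_S}-\Phi(\mathbf q_h) \tag{5.2}
$$

over the pairs in $\mathbb V_h\times\mathbf X_h$ that satisfy

$$
\big|\mathbf q_h|_S(z)\big|_{B_S}^2\le\beta_h(z),\qquad\ell^2\le\beta_h(z)\le1\qquad\text{for all vertices }z\text{ of all }S\in\mathcal T_h^\Omega. \tag{5.3}
$$

As with the quadrature in [2], the discrete energy is chosen to dominate the exact one.

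The functional $\Phi$ is computed exactly by taking for $\chi$ a piecewise affine function that equals $1$ on the simplices meeting $\bar E$. The inequality $|\mathbf y|^2\le\beta$ is equivalent to $|(2\mathbf y,\beta-1)|\le\beta+1$. Thus (5.2)–(5.3) is a sparse second-order cone program with $O(\#\mathcal T_h)$ variables and $O(\#\mathcal T_h)$ cones of fixed dimension, to which interior point methods apply [8].

**Theorem 5.1** (Convergence with inexact solutions). *Let $k=1$ and $h\le h_0$. The program (5.2)–(5.3) has a solution. Let $(\beta_h,\mathbf q_h)$ be any feasible pair whose value exceeds the minimum by at most $\mathrm{tol}$. Then this pair lies in $\mathcal K$, and*

$$
\mathcal G(\beta_h,\mathbf q_h)\le\mathcal G_h(\beta_h,\mathbf q_h)\le ch+\mathrm{tol}.
$$

*In particular, the estimates of Theorem 4.2 hold with $\mu=1/2$ if $\mathrm{tol}\le h$.*

*Proof.* On each $S\in\mathcal T_h^\Omega$ the function $|\mathbf q_h|_{B_S}^2-\beta_h$ is convex and nonpositive at the vertices, so it is nonpositive on $S$. By (5.1), every feasible pair therefore lies in $\mathcal K_h$ and satisfies $\mathcal G\le\mathcal G_h$.

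Let $(\tilde\beta,\tilde{\mathbf q})$ be the pair from the proof of Theorem 4.2. Since $k=1$, we have $\ell^2\le\tilde\beta\le1$. By (5.1), the pair $(\tilde\beta,(1+c_2h)^{-1/2}\tilde{\mathbf q})$ is feasible. The quantities $\int_\Omega|\nabla\tilde\beta|_A$ and $\Phi(\tilde{\mathbf q})$ are bounded, so the value of this pair is at most $\mathcal G(\tilde\beta,\tilde{\mathbf q})+ch\le ch$. The feasible set is compact, so the minimum is attained. Theorem 3.3 gives the last assertion. ∎

**Remark 5.2** (Stopping criterion and certification). A primal-dual solver may be stopped once its iterate is feasible and its duality gap is below $h$. Whatever solver is used, (3.8)–(3.10) hold for every feasible iterate with the computed number $\mathcal G_h$ in place of $\mathcal G$. These bounds include both the discretization error and the solver error.

## 6. Regularized Flows

Theorem 3.3 applies to any admissible pair, whether or not it comes from a mesh. We use it here to estimate the error of the two classical regularizations,

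$$
\operatorname{div}_g\left(\frac{\nabla_gu^\varepsilon}{W}\right)=W,\qquad W=\sqrt{\varepsilon^2+|\nabla u^\varepsilon|_g^2}, \tag{6.1}
$$

and

$$
\operatorname{div}_g\left(|\nabla u^\varepsilon|_g^{p-2}\nabla_gu^\varepsilon\right)=|\nabla u^\varepsilon|_g^p,\qquad p=1+\varepsilon. \tag{6.2}
$$

We assume that, for some $\Lambda>0$ independent of $\varepsilon$,

$$
u^\varepsilon=0\ \text{on }\bar E,\qquad u^\varepsilon\ge T\ \text{on }\partial D,\qquad u^\varepsilon\ge-\Lambda\varepsilon\ \text{ and }\ |\nabla u^\varepsilon|_g\le\Lambda\ \text{ in }\Omega. \tag{6.3}
$$

The last two conditions are among the a priori estimates in the existence proofs of [12, §3] and [13, 18]. The condition on $\partial D$ holds eventually along those approximations, because they converge locally uniformly and $u>T$ on $\partial D$.

**Theorem 6.1** (Regularization error). *Let $0<\varepsilon\le1$. Let $u^\varepsilon$ be Lipschitz on $\bar D$, satisfy (6.3), and solve (6.1) or (6.2) weakly in $\Omega$. Then $U^\varepsilon=\min\{\max\{u^\varepsilon,0\},T\}$ is the arrival time of a pair in $\mathcal K$ with gap at most $c\varepsilon$, where $c$ depends also on $\Lambda$. In particular,*

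$$
\left(\int_0^T\!\!\int_{\{u=t\}}|U^\varepsilon-t|^2\,d\mathcal H\,dt\right)^{1/2}\le c\varepsilon^{1/2},\qquad\|U^\varepsilon-u_T\|_{L^{3d/(d-1)}(D)}\le c\varepsilon^{1/3},
$$

*and $\|U^\varepsilon-u_T\|_{L^\infty(D)}\le c\varepsilon^{1/(d+2)}$.*

*Proof.* Write $H=|\nabla u^\varepsilon|_g$. Let $\lambda=H/W$ in case (6.1) and $\lambda=(H/\Lambda)^\varepsilon$ in case (6.2). In both cases $0\le\lambda\le1$ and

$$
H(1-\lambda)\le c\varepsilon. \tag{6.4}
$$

Indeed, the left hand side is at most $W-H\le\varepsilon$ in the first case, and at most $\varepsilon H\log(\Lambda/H)\le\varepsilon\Lambda$ in the second.

Set $b=e^{-U^\varepsilon}\in\mathcal X$ and

$$
\mathbf q_0=-\lambda e^{-u^\varepsilon}\frac{A\nabla u^\varepsilon}{|\nabla u^\varepsilon|_A},
$$

with $\mathbf q_0=0$ where $H=0$. By (6.3), $|\mathbf q_0|_B\le e^{\Lambda\varepsilon}b$. The divergence $f=\operatorname{div}\mathbf q_0$ equals $-\gamma e^{-u^\varepsilon}\varepsilon^2/W$ in case (6.1) and vanishes in case (6.2). Thus $|f|\le c\varepsilon$.

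Extend $f$ by zero outside $\Omega$ and let

$$
\mathbf y(x)=\mathbf e_1\int_{-\infty}^{x_1}f(s,x_2,\dots,x_d)\,ds.
$$

Then $\operatorname{div}\mathbf y=f$ and $|\mathbf y|\le c\varepsilon$. Since $b\ge\ell$, there is a constant $c_3$ such that $\mathbf q=(1+c_3\varepsilon)^{-1}(\mathbf q_0-\mathbf y)$ satisfies $|\mathbf q|_B\le b$. Hence $(b^2,\mathbf q)\in\mathcal K$ and $|\mathbf q-\mathbf q_0|\le c\varepsilon$.

We have $b=e^{-u^\varepsilon}$ on $\{0<u^\varepsilon<T\}$, and $\nabla b=0$ a.e. elsewhere. Evaluating $\Phi$ with $\chi=b$ and using (6.4), we obtain

$$
\mathcal G(b^2,\mathbf q)=\int_{\{0<u^\varepsilon<T\}}\gamma\,b^2H(1-\lambda)+\int_\Omega(\mathbf q_0-\mathbf q)\cdot\nabla b\le c\varepsilon.
$$

The integral bounds follow from Theorem 3.3.

Finally, extend $U^\varepsilon-u_T$ by zero to $\mathbb R^d$. It is Lipschitz uniformly in $\varepsilon$. If its maximum modulus is $m$, then its modulus is at least $m/2$ on a ball of radius $m/c$. Therefore

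$$
m^{d+2}\le c\|U^\varepsilon-u_T\|^3_{L^{3d/(d-1)}(D)}\le c\varepsilon.\qquad∎
$$
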